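# Growth gaps for Kazhdan groups, irreducible lattices and acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Skenderi and Yehuda showed that the existence of a growth gap depends on the generating set for $\Lambda\times\Lambda$, where $\Lambda$ is an irreducible lattice in a higher rank real Lie group with property (T). We prove that every infinite Kazhdan group has generating sets with arbitrarily large gaps. We deduce the dependence for every product of two infinite Kazhdan groups, and for some irreducible lattices that are hereditarily just infinite. In the opposite direction, we prove that the existence of a gap is independent of the generating set for every finitely generated acylindrically hyperbolic group. For this we show that every word metric on such a group has purely exponential growth, and that a subgroup has full growth rate exactly when it is co-amenable.

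## 1. Introduction

All generating sets are finite and symmetric, and may contain $1$. For a generating set $S$ of an infinite group $G$, with balls $B_S(n)$, put
$$\omega_S(H)=\limsup_{n\to\infty}\frac1n\log|H\cap B_S(n)|,\qquad \operatorname{Gap}_S(G)=\omega_S(G)-\sup_{[G:H]=\infty}\omega_S(H).$$
We say that $S$ *has a gap* if $\operatorname{Gap}_S(G)>0$.

An action of $G$ on a set is *amenable* if it preserves a mean. A subgroup $H$ is *co-amenable* if the action on $G/H$ is amenable. The group $G$ has *property (FM)* if every amenable action has a finite orbit [GM, Co]. Property (T) implies (FM).

### Previous results

Li and Wise [LW, Problem 9.1] asked whether having a gap is independent of $S$; see also [CLWY]. The best results I know are the following.

* Skenderi and Yehuda [SY] showed that a lattice $\Lambda$ in a real semisimple Lie group with (T) has a generating set with a gap. Their main theorem says that, for $\Lambda$ irreducible of higher rank, $\Lambda\times\Lambda$ has one generating set with a gap and one without. Their proof uses the Corlette–Leuzinger gap theorems, Anosov semigroups and the normal subgroup theorem.
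* In a non-elementary hyperbolic group, $\omega_S(H)=\omega_S(G)$ if and only if $H$ is co-amenable (Coulon–Dal'Bo–Sambusetti [CDS]). This was extended to strongly positively recurrent actions on proper hyperbolic spaces in [CDST]. For non-elementary hyperbolic groups, having a gap is equivalent to (FM), so it is independent of $S$ [SY].
* For arbitrary word metrics on acylindrically hyperbolic groups, Ding and Yang [DY1, DY2] proved that infinite normal subgroups satisfy $\omega_S(H)>\omega_S(G)/2$. For mapping class groups they proved $|B_S(n)|\le n^de^{\omega_S(G)n}$. They leave open whether full growth characterizes co-amenability, and whether growth is purely exponential. The latter was known when the Cayley graph has a strongly contracting element [Ya].

### New results

**Theorem A.** *Every infinite finitely generated group $G$ with (FM) has a generating set with a gap. In fact $\sup_S\operatorname{Gap}_S(G)=\infty$.*

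**Theorem B.** *Each of the following groups has a generating set with no gap, and also generating sets with arbitrarily large gaps.*

1. *$G_1\times G_2$, for any infinite finitely generated groups $G_1,G_2$ with (FM).*
2. *$\mathrm{SO}_5(\mathbb Z[1/pq])$, for distinct odd primes $p,q$, where the quadratic form is the sum of five squares.*

Part (1) contains the main theorem of [SY]. The groups in (2) are irreducible lattices in $\mathrm{SO}_5(\mathbb Q_p)\times \mathrm{SO}_5(\mathbb Q_q)$. They are hereditarily just infinite: every nontrivial normal subgroup of a finite-index subgroup has finite index. So dependence on the generating set occurs in groups that are not virtually products of infinite groups.

**Theorem C.** *Let $G$ be a finitely generated acylindrically hyperbolic group, let $S$ be any generating set, and put $\omega=\omega_S(G)$.*

1. *There is $C$ such that $e^{\omega n}\le|B_S(n)|\le Ce^{\omega n}$ for all $n$.*
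2. *A subgroup $H$ satisfies $\omega_S(H)=\omega$ if and only if it is co-amenable.*
3. *$S$ has a gap if and only if $G$ has (FM).*

Parts (1) and (2) answer the two questions of Ding and Yang. Part (3) extends the independence theorem of [SY]. For example, $\mathrm{Out}(F_n)$ is acylindrically hyperbolic [Os] and has (T) for $n\ge5$ [KNO, KKN], so all its generating sets have a gap. By (2), the Torelli group is exponentially negligible in every Cayley graph of the mapping class group of a closed surface of genus at least $2$.

The methods also give a complete answer for products of such groups.

**Theorem D.** *Let $G=G_1\times\dots\times G_k$ be a product of finitely generated acylindrically hyperbolic groups.*

1. *If some $G_i$ fails (FM), no generating set of $G$ has a gap.*
2. *If $k=1$ and $G$ has (FM), every generating set has a gap.*
3. *If $k\ge2$ and all $G_i$ have (FM), some generating sets have a gap and some do not.*

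I do not know whether every generating set of $\mathrm{SL}_3(\mathbb Z)$ has a gap.

## 2. Preliminaries

Let $Y$ be a nonempty $G$-set, with stabilizers $G_y$ and permutation representation $\lambda$ on $\ell^2(Y)$. For a summable function $p$ on $G$, write $\lambda(p)=\sum_g p(g)\lambda(g)$, and similarly for other representations. The operators $\lambda(g)$ have nonnegative matrix entries, so
$$0\le p\le p'\quad\Longrightarrow\quad\|\lambda(p)\|\le\|\lambda(p')\|.$$

Let $\mu$ be the uniform probability measure on a generating set containing $1$. The following conditions are well known to be equivalent:

* the action is amenable;
* the action has Følner sets;
* $\|\lambda(\mu)\|=1$.

The norm $\|\lambda(\mu)\|$ is the supremum of the corresponding norms on the orbits. Thus it does not matter whether (FM) is defined using countable sets or arbitrary sets. It also follows that an infinite group $G$ has (FM) if and only if its action on
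$$Y_\infty=\bigsqcup_{[G:H]=\infty}G/H$$
is non-amenable. The stabilizers of this action are exactly the infinite-index subgroups.

## 3. Generating sets with a gap

Theorem A is the case $Y=Y_\infty$ of the next proposition.

**Proposition 3.1.** *Let a finitely generated group $G$ act non-amenably on $Y$. There are generating sets $S_n$ with*
$$\omega_{S_n}(G)-\sup_{y\in Y}\omega_{S_n}(G_y)\longrightarrow\infty .$$

We take as generators the typical positions of a random walk. Level sets of convolution powers were used by Thom [Th] to obtain small spectral radius. The lower bound (3.2) is the argument behind Guivarc'h's inequality between entropy, drift and growth.

*Proof.* Let $\mu$ be uniform on a generating set $U\ni1$. Let $\mu^n$ be its convolution powers and $(Z_n)$ the associated random walk. The Shannon theorem of Kaimanovich–Vershik and Derriennic [KV] gives a constant $h\ge 0$ such that
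$$-\tfrac1n\log\mu^n(Z_n)\to h\quad\text{almost surely.}$$
Write $\|\lambda(\mu)\|=e^{-\alpha}$, where $\alpha>0$. Since $\mu^n(g)\le\langle\lambda(\mu^n)\delta_y,\delta_{gy}\rangle\le e^{-\alpha n}$, we have $h\ge\alpha$.

The set
$$T_n=\{g:\mu^n(g)\ge e^{-(h+\alpha/2)n}\}$$
is finite and symmetric, and $p_n:=1-\mu^n(T_n)\to0$. Fix an integer $q$ such that $|B_U(\lceil n/q\rceil)|\le e^{\alpha n/2}$ for all large $n$. For such $n$ put
$$S=S_n=T_n\cup B_U(\lceil n/q\rceil).$$

*Stabilizers.* Since $\mathbf 1_{T_n}\le e^{(h+\alpha/2)n}\mu^n$ and $h\ge\alpha$,
$$\|\lambda(\mathbf 1_S)\|\le e^{(h-\alpha/2)n}+e^{\alpha n/2}\le2e^{(h-\alpha/2)n}.$$
We have $B_S(k)=S^k$, so $|G_y\cap B_S(k)|\le\langle\lambda(\mathbf 1_S)^k\delta_y,\delta_y\rangle$. Hence, for every $y$,
$$\omega_S(G_y)\le(h-\alpha/2)n+\log2.\tag{3.1}$$

*The whole group.* Fix $n$ and $\varepsilon>0$. The element $Z_{nk}$ is a product of $k$ independent elements of law $\mu^n$. Each has $S$-length at most $q$, and has $S$-length at most $1$ with probability at least $1-p_n$. By the law of large numbers and the Shannon theorem, with probability tending to $1$ as $k\to\infty$,
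$$|Z_{nk}|_S\le(1+qp_n+\varepsilon)k\qquad\text{and}\qquad\mu^{nk}(Z_{nk})\le e^{-(h-\varepsilon)nk}.$$
For large $k$, the $S$-ball of radius $(1+qp_n+\varepsilon)k$ therefore has at least $\frac12e^{(h-\varepsilon)nk}$ elements. Letting $k\to\infty$ and then $\varepsilon\to0$ gives
$$\omega_S(G)\ge\frac{hn}{1+qp_n}=hn-o(n).\tag{3.2}$$
By (3.1) and (3.2), the difference in the statement is at least $\alpha n/2-o(n)$. ∎

## 4. Generating sets without a gap

**Lemma 4.1.** *Let $T_1,T_2\subset G$ be finite symmetric sets containing $1$, with $T_1T_2=T_2T_1$. Suppose that $S=T_1\cup T_2$ generates $G$ and that both $H_i=\langle T_i\rangle$ have infinite index. Then $S$ has no gap.*

*Proof.* Rearranging words gives $B_S(n)=\bigcup_{j=0}^nT_1^jT_2^{n-j}$. Since $T_i^j\subset H_i\cap B_S(j)$, it follows that $\omega_S(G)\le\max_i\omega_S(H_i)$. ∎

**Proof of Theorem B(1).** Lemma 4.1 applies to generating sets of the two factors. By Theorem A, it remains to recall why $G_1\times G_2$ has (FM); compare [Co].

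Suppose the product preserves a mean on $Y$. Let $Y_i$ be the set of points with finite $G_i$-orbit. The complement of $Y_i$ has mean $0$, since otherwise $G_i$ would act amenably on it with no finite orbit. So $Y_1\cap Y_2\neq\emptyset$. The stabilizer of a point in this intersection contains a product of finite-index subgroups of $G_1$ and $G_2$. ∎

**Proof of Theorem B(2).** Let $\Gamma=\mathrm{SO}_5(\mathbb Z[1/pq])$. For $t\in\{p,q\}$ put $L_t=\mathrm{SO}_5(\mathbb Q_t)$ and $K_t=\mathrm{SO}_5(\mathbb Z_t)$. Embed $\Gamma$ diagonally in $L=L_p\times L_q$, and let $K=K_p\times K_q$. The group $\Gamma\cap K=\mathrm{SO}_5(\mathbb Z)$ is finite, so $\Gamma$ is discrete. We claim that
$$\Gamma K=L.\tag{4.1}$$

Given $(g_p,g_q)\in L$, let $M\subset\mathbb Q^5$ be the $\mathbb Z$-lattice whose completion is $g_t\mathbb Z_t^5$ for $t=p,q$ and is standard at every other prime. It is positive definite, integral and unimodular. Every such lattice of rank $5$ has an orthonormal basis [OM, §106], which we may take positively oriented. So $M=\gamma\mathbb Z^5$ for some $\gamma\in\mathrm{SO}_5(\mathbb Q)$. Comparing completions gives $\gamma\in\Gamma$ and $\gamma^{-1}g_t\in K_t$. This proves (4.1).

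In particular, $\Gamma$ is a cocompact lattice in $L$. For odd $t$ the form has Witt index $2$ over $\mathbb Q_t$, so $L_t$ has rank $2$. Hence each $L_t$ is noncompact, has (T) and is compactly generated, and $\Gamma$ is an infinite Kazhdan group [BHV, §§1.3, 1.6, 1.7]. Theorem A gives arbitrarily large gaps.

Choose compact, symmetric, $K_t$-bi-invariant sets $C_t\supset K_t$ that generate $L_t$. Define the finite symmetric sets
$$T_1=\Gamma\cap(C_p\times K_q),\qquad T_2=\Gamma\cap(K_p\times C_q).$$
For $K$-bi-invariant sets $A,A'\subset L$ we have
$$\Gamma\cap AA'=(\Gamma\cap A)(\Gamma\cap A').$$
Indeed, if $\gamma=aa'$, use (4.1) to write $a=\gamma_1k$. Then $\gamma_1\in\Gamma\cap A$ and $\gamma_1^{-1}\gamma=ka'\in\Gamma\cap A'$.

It follows that $T_1T_2=\Gamma\cap(C_p\times C_q)=T_2T_1$, and that the powers of this set exhaust $\Gamma$. The group $\langle T_1\rangle$ has bounded image in $L_q$, while $\Gamma$ has unbounded image by (4.1). So $\langle T_1\rangle$ has infinite index, and likewise $\langle T_2\rangle$. Lemma 4.1 applies. ∎

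By Margulis's normal subgroup theorem for $S$-arithmetic groups of higher rank [Ma, Chapter VIII], a normal subgroup of a finite-index subgroup of $\Gamma$ is central in $\mathrm{SO}_5$ or has finite index. Since $\mathrm{SO}_5$ has trivial centre, $\Gamma$ is hereditarily just infinite, as stated in the introduction.

## 5. Straight factorizations and purely exponential growth

Let $G$ be finitely generated and acylindrically hyperbolic. Then $G$ acts by isometries on a geodesic hyperbolic space $(X,d_X)$ with the following properties [Os, Theorem 1.1].

* For each $\epsilon$ there are $R,N$ such that, whenever $d_X(p,p')\ge R$, at most $N$ elements move both $p$ and $p'$ by at most $\epsilon$.
* There are infinitely many loxodromic elements with pairwise disjoint pairs of fixed points in $\partial X$.

In particular, $G$ has exponential growth.

Fix $o\in X$ and write $(\cdot|\cdot)$ for the Gromov product at $o$. Fix $\delta$ such that $(p|p'')\ge\min\{(p|p'),(p'|p'')\}-\delta$ for all points $p,p',p''$.

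Given $S$, write $|g|$ for word length, $B_n$ and $\Sigma_n$ for the balls and spheres, and $\omega=\omega_S(G)>0$. Put $\ell(g)=d_X(o,go)$. We rescale $X$ at the outset so that $\ell(g)\le|g|$.

Call a factorization $w=x_1\cdots x_k$ **$D$-straight** if $\sum_i\ell(x_i)\le\ell(w)+D$. Merging adjacent factors preserves $D$-straightness. Replacing one factor by a $D'$-straight factorization of it gives a $(D+D')$-straight factorization.

**Lemma 5.1.** *For each $D\ge0$ there are $R(D),N(D)$ with the following property. For $a,a'\in G$ with $\ell(a),\ell(a')\ge R(D)$, there is a set $E_D(a,a')$ of at most $N(D)$ elements such that, if $w=xaz=x'a'z'$ are $D$-straight and $|\ell(x)-\ell(x')|\le1$, then $x^{-1}x'\in E_D(a,a')$.*

*In particular, for fixed $w$ and such an $a$, at most $N(D)(t+1)$ of the $D$-straight factorizations $w=xaz$ have $\ell(x)$ in a given interval of length $t$.*

*Proof.* Let $\epsilon=1+2D+2\delta$, and let $R,N$ be acylindricity constants for $2\epsilon$. Suppose that $p$ and $p'$ both satisfy $d_X(o,\cdot)+d_X(\cdot,wo)\le\ell(w)+D$. Hyperbolicity, applied to $p,wo,p'$, gives
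$$d_X(p,p')\le|d_X(o,p)-d_X(o,p')|+D+2\delta.\tag{5.1}$$

Choose a point $p_a$ at distance $R$ from $o$ on a geodesic $[o,ao]$, and choose $p_{a'}$ likewise. By straightness, (5.1) applies to the pair $xo,x'o$ and to the pair $xp_a,x'p_{a'}$. Straightness also gives
$$\ell(x)+R-D\le d_X(o,xp_a)\le\ell(x)+R,$$
and the same with primes. So $x^{-1}x'$ belongs to
$$E_D(a,a')=\{\gamma:\ d_X(o,\gamma o)\le\epsilon,\ d_X(p_a,\gamma p_{a'})\le\epsilon\}.$$
If $\gamma_0,\gamma$ lie in this set, then $\gamma_0^{-1}\gamma$ moves $o$ and $p_{a'}$ by at most $2\epsilon$. So the set has at most $N$ elements. ∎

The next lemma is a form of the standard extension lemma; compare [Ya].

**Lemma 5.2.** *For each integer $t\ge3$ there are $K\ge0$ and a finite symmetric set $F\subset G$ with $|F|\ge t$ such that:*

* *$\ell(a)\ge R(K)$ for all $a\in F$;*
* *for any $g,h\in G$, the factorization $g\cdot a\cdot h$ is $K$-straight for all but at most two $a\in F$.*

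*Proof.* Take loxodromics $b_1,\dots,b_t$ with disjoint pairs of fixed points, and let $F=\{b_i^{\pm m}\}$. There is $D_0$, independent of $m$, such that $(ao|a'o)\le D_0$ for distinct $a,a'\in F$. Put $D_1=D_0+\delta$ and $K=4D_1+2\delta$. Choose $m$ so large that $|F|=2t$ and $\ell(a)>\max\{R(K),2D_1+\delta\}$ for all $a\in F$.

For any $p\in X$, at most one $a\in F$ has $(p|ao)>D_1$. So all but at most two $a\in F$ satisfy
$$(g^{-1}o|ao)\le D_1\quad\text{and}\quad(a^{-1}o|ho)\le D_1.$$
For these, $(ao|aho)=\ell(a)-(a^{-1}o|ho)>D_1+\delta$. Hyperbolicity then forces $(g^{-1}o|aho)\le D_1+\delta$. Hence
$$\ell(gah)\ge\ell(g)+\ell(ah)-2D_1-2\delta\ge\ell(g)+\ell(a)+\ell(h)-K.\qquad∎$$

Fix $F$ and $K$ for $t=3$, and let $r=\max_{a\in F}|a|$.

**Proof of Theorem C(1).** Put $c_n=|\Sigma_n|e^{-\omega n}$. Sphere sizes are submultiplicative, so $c_{m+n}\le c_mc_n$, and $c_n\ge1$ by Fekete's lemma.

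For each pair $(g,h)$ with $|g|+|h|=n$, choose $a\in F$ such that $g\cdot a\cdot h$ is $K$-straight. By Lemma 5.1, the map $(g,h)\mapsto(gah,a)\in B_{n+r}\times F$ has fibres of size at most $N(K)(n+1)$. Since $|B_{n+r}|\le|B_r||B_n|$, there is $C$ with
$$\sum_{j=0}^nc_jc_{n-j}\le C(n+1)\sum_{i=0}^nc_ie^{-\omega(n-i)}.$$

Let $P(z)=\sum_{n\ge0}c_nz^{n+1}$ for $0<z<1$. Multiply the inequality by $z^n$ and sum over $n$. Using $n+1\le(i+1)(n-i+1)$ and $\omega>0$, we obtain
$$P(z)^2\le C'P'(z).$$
Integrating $(-1/P)'\ge1/C'$ from $z$ to $1$ gives $P(z)\le C'/(1-z)$. Taking $z=1-1/(n+2)$ gives $\sum_{j\le n}c_j\le C''(n+1)$.

Finally, $\sqrt{c_n}\le(c_j+c_{n-j})/2$ for each $0\le j\le n$. Averaging over $j$ gives $\sqrt{c_n}\le C''$. Thus, for some $C_0$,
$$e^{\omega n}\le|\Sigma_n|\le C_0e^{\omega n}.\tag{5.2}$$
Summing over spheres proves the claim. ∎

## 6. Amenable actions have stabilizers of nearly full growth

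**Proposition 6.1.** *Let $G=G_1\times\dots\times G_k$, $k\ge1$, be a product of finitely generated acylindrically hyperbolic groups, with any generating set $S$. If $G$ acts amenably on $Y$, then $\sup_y\omega_S(G_y)=\omega_S(G)$.*

*Proof.* Each factor gives a displacement function $\ell_i$ on $G$, which we scale so that $\ell_i\le|\cdot|_S$. Take $F_i\subset G_i$ and $K_i$ from Lemma 5.2, with $|F_i|\ge12k$. In this proof only, put $F=\prod_iF_i$ and $r=\max_{a\in F}|a|_S$.

Call a factorization *straight* if its $i$-th coordinate is $K_i$-straight for every $i$. For fixed $g,h$, the factorization $g\cdot a\cdot h$ is straight for at least $5/6$ of the elements $a\in F$.

Fix $n\ge1$. Let $\mathcal T=F\times B_S(n)\times F$, and write $[t]=agb$ for $t=(a,g,b)\in\mathcal T$. The involution $(a,g,b)\mapsto(b^{-1},g^{-1},a^{-1})$ inverts $[t]$. We use the right action $y\cdot g=g^{-1}y$.

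By the Følner condition, there is a finite nonempty $A\subset Y$ such that at least $\frac23|A||\mathcal T|$ pairs $(y,t)\in A\times\mathcal T$ satisfy $y\cdot[t]\in A$. Repeatedly delete any point from which fewer than $|\mathcal T|/3$ elements of $\mathcal T$ lead into the current set. By the involution, each deletion destroys fewer than $\frac23|\mathcal T|$ pairs. So the process stops at a nonempty set $A'$. Fix $y\in A'$.

Consider sequences $t_j=(a_j,g_j,b_j)$, $1\le j\le m$, with partial products $w_j=[t_1]\cdots[t_j]$ and $w_0=1$, such that for every $j$
$$y\cdot w_j\in A'\qquad\text{and}\qquad w_j=w_{j-1}\cdot a_j\cdot(g_jb_j)\ \text{ is straight}.$$
At each step there are at least $(\frac13-\frac16)|\mathcal T|\ge|B_S(n)|$ choices.

Conversely, suppose $w_j$ is given. Then $|\ell_i(w_{j-1})-\ell_i(w_j)|\le n+2r$ for all $i$. Lemma 5.1, applied in each coordinate, leaves at most $Cn^k$ possibilities for $(w_{j-1},a_j,b_j)$, with $C$ independent of $n$ and $j$. These data determine $g_j$.

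So at least $(|B_S(n)|/(Cn^k))^m$ elements $w\in B_S(m(n+2r))$ satisfy $y\cdot w\in A'$. They lie in a finite union of right cosets of $G_y$ that does not depend on $m$. Therefore
$$\omega_S(G_y)\ge\frac{\log|B_S(n)|-\log(Cn^k)}{n+2r}.$$
The right side tends to $\omega_S(G)$ as $n\to\infty$. ∎

## 7. Non-amenable actions have stabilizers of smaller growth

We return to the notation of Section 5.

**Proposition 7.1.** *If the acylindrically hyperbolic group $G$ acts non-amenably on $Y$, then $\sup_y\omega_S(G_y)<\omega$.*

Let $\mu$ be uniform on $S\cup\{1\}$, so that $\rho:=\|\lambda(\mu)\|<1$. Put $\beta_n=\|\lambda(\mathbf 1_{\Sigma_n})\|$. Then $\beta_{m+n}\le\beta_m\beta_n$ and $|G_y\cap\Sigma_n|\le\beta_n$. It therefore suffices to find one $n\ge1$ with $\beta_n<e^{\omega n}$. We assume instead that
$$\beta_n\ge e^{\omega n}\quad\text{for all }n,\tag{7.1}$$
and derive a contradiction.

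The plan is to construct a random geodesic along which a matrix coefficient $\varphi$ is usually bounded below. We then join two such geodesics by a bounded word, chosen so that $\varphi$ is usually small after the junction. The junction can be located from the product, and this yields on the order of $ne^{\omega n}$ elements in $B_{n+O(1)}$, contrary to (5.2).

The operator-valued Poincaré series in Step 1 follows the idea of [CDST]. The lower bound on its norm is analogous to the mean-field bound for the susceptibility in percolation.

### Step 1. A stationary random geodesic

Let $T$ be the shift on $S^{\mathbb Z}$. A sequence $\xi=(s_j)$ defines a path in $G$ by $\xi_0=1$ and $\xi_{j+1}=\xi_js_j$. Thus $(T^i\xi)_j=\xi_i^{-1}\xi_{i+j}$. Let $\Omega$ be the closed invariant set of sequences whose path is a word geodesic.

**Lemma 7.2.** *There are a $T$-invariant probability measure $\nu$ on $\Omega$, a unitary representation $(\pi,\mathcal H)$ with $\|\pi(\mu)\|\le\rho$, a unit vector $f\in\mathcal H$ and a constant $C_1$ such that $\varphi(g):=\langle\pi(g)f,f\rangle$ takes values in $[0,1]$ and*
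$$\nu\{\xi_{|g|}=g\}\le C_1e^{-\omega|g|}\varphi(g)\qquad(g\in G).\tag{7.2}$$

*Proof.* Put $p_t(g)=e^{-t|g|}$. For $\omega<t\le\omega+1$, let $Q_t=\lambda(p_t)$ and $\tau=1/(t-\omega)$. The operator $Q_t$ is self-adjoint. We claim that
$$\tau\le\|Q_t\|\le2C_0\tau.\tag{7.3}$$

The upper bound follows from (5.2). For the lower bound, take $s<\omega$ and put $p_{s,n}=p_s\mathbf 1_{B_n}$. Split a geodesic word of length $m\le n$ at each position, and use the identity
$$e^{-sm}=e^{-tm}+(1-e^{-(t-s)})\sum_{j=0}^{m-1}e^{-tj}e^{-s(m-j)}.$$
This gives $p_{s,n}\le p_t+(t-s)\,p_t*p_{s,n}$. Therefore
$$\|\lambda(p_{s,n})\|\le\|Q_t\|+(t-s)\|Q_t\|\,\|\lambda(p_{s,n})\|.$$
By (7.1), $\|\lambda(p_{s,n})\|\ge e^{-sn}\beta_n\to\infty$. So $(t-s)\|Q_t\|\ge1$, and letting $s\uparrow\omega$ proves (7.3).

Choose a unit vector $v_t\ge0$ with $\langle Q_tv_t,v_t\rangle\ge\tau/2$. Give $w\in G$ the weight
$$m_t(w)=e^{-t|w|}\langle\lambda(w)v_t,v_t\rangle\ge0.$$
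The total weight lies between $\tau/2$ and $2C_0\tau$, and each sphere has weight at most $C_0$. So the elements of length at least $\lfloor\tau/(4C_0)\rfloor$ have total weight at least $\tau/4$. Hence, for some $c>0$ and all large $\tau$,
$$M_t:=\sum_w|w|\,m_t(w)\ge c\tau^2.$$

Fix a geodesic word for each $w$. Choose a pair $(w,j)$ with $0\le j<|w|$ with probability $m_t(w)/M_t$. Place the word of $w$ so that its $(j+1)$-st letter has index $0$, and pad it on both sides with a fixed letter. Let $\nu_t$ be the law of the resulting sequence.

The measures $T_*\nu_t$ and $\nu_t$ differ by $O(1/\tau)$ in total variation. For fixed $k$, the event $j+k>|w|$ has probability $O(k/\tau)$. Outside this event $|\xi_k|=k$, and $\xi_k=g$ implies that $w=xgz$ with $|x|=j$ and $|w|=|x|+k+|z|$. So for $g\in\Sigma_k$,
$$\begin{aligned}\nu_t\{\xi_k=g\}&\le O(k/\tau)+M_t^{-1}\sum_{x,z}e^{-t(|x|+k+|z|)}\langle\lambda(xgz)v_t,v_t\rangle\\&=O(k/\tau)+M_t^{-1}e^{-tk}\langle\lambda(g)Q_tv_t,Q_tv_t\rangle\\&\le O(k/\tau)+C_1e^{-\omega k}\varphi_t(g).\end{aligned}$$
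Here $C_1=4C_0^2/c$, and $\varphi_t$ is the matrix coefficient of the nonnegative unit vector $f_t=Q_tv_t/\|Q_tv_t\|$.

Let $t\downarrow\omega$ along a sequence for which $\nu_t\to\nu$ weakly and $\varphi_t\to\varphi$ pointwise. Then $\nu$ is invariant, is supported on $\Omega$, and satisfies (7.2). Let $(\pi,\mathcal H,f)$ be the cyclic representation of the positive definite function $\varphi$. For finitely supported $p$,
$$\|\pi(\mu)\pi(p)f\|=\lim\|\lambda(\mu)\lambda(p)f_t\|\le\rho\|\pi(p)f\|.$$
So $\|\pi(\mu)\|\le\rho$. ∎

We record two consequences of (7.2) and (5.2). For measurable $\Omega'\subset\Omega$, $k\ge0$ and $\varepsilon>0$,
$$|\{\xi_k:\xi\in\Omega'\}|\ge\nu(\Omega')e^{\omega k}/C_1,\tag{7.4}$$
$$\nu\{\varphi(\xi_k)<\varepsilon\}\le C_0C_1\varepsilon.\tag{7.5}$$

### Step 2. Behaviour of the path in $X$

By Kingman's subadditive ergodic theorem, $\ell(\xi_k)/k$ converges almost surely to a $T$-invariant function $\sigma(\xi)$. By invariance of $\nu$ and $\sigma$,
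$$\ell(\xi_{-k})/k\to\sigma\qquad\text{and}\qquad\ell(\xi_{-k}^{-1}\xi_k)/k\to2\sigma$$
in measure. The first convergence is also almost sure, by Kingman's theorem for $T^{-1}$.

**Lemma 7.3.** *Almost surely, $\sigma(\xi)>0$ and $\Delta(\xi):=\sup_{i,j\ge0}(\xi_{-i}o|\xi_jo)<\infty$.*

*Proof.* Suppose that $\nu\{\sigma=0\}=2p>0$, and let $\theta>0$. By (7.4), for large $j$ at least $pe^{\omega j}/C_1$ elements $g\in\Sigma_j$ have $\ell(g)\le\theta j$. For $n<j\le2n$, pair these elements with all $h\in\Sigma_{3n-j}$. For large $n$ this gives at least $pne^{3\omega n}/C_1$ pairs.

Map each pair to $(gah,a)\in B_{3n+r}\times F$, with $g\cdot a\cdot h$ being $K$-straight. By Lemma 5.1, the fibres have size at most $N(K)(2\theta n+1)$. Using (5.2) and letting $n\to\infty$, we get $p\le C\theta$, with $C$ independent of $\theta$. This is false for small $\theta$. So $\sigma>0$ almost surely.

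For the second assertion, induction on $m$ gives, for any points of $X$,
$$(p_0|p_m)\ge\min_{0\le i<m}\{(p_i|p_{i+1})-(i+1)\delta\}.$$
Also $(p_i|p_{i+1})\ge d_X(o,p_i)-d_X(p_i,p_{i+1})$.

Fix a typical $\xi$ and an integer $q\ge1$ with $\sigma q\ge2\delta$. Let $k$ be so large that $\ell(\xi_{\pm j})\ge\sigma j/2$ for all $j\ge k$. Go from $\xi_k$ to $\xi_j$ in steps of $q$ letters, the last step possibly shorter, and do the same in negative time. We obtain
$$(\xi_ko|\xi_jo),\ (\xi_{-k}o|\xi_{-j}o)\ \ge\ \sigma k/2-q-\delta\qquad(j\ge k).$$

On the other hand, $(\xi_{-k}o|\xi_ko)/k\to0$ in measure, hence almost surely along a subsequence. Fix a large $k$ in this subsequence. Hyperbolicity forces
$$(\xi_{-i}o|\xi_jo)\le(\xi_{-k}o|\xi_ko)+2\delta\qquad(i,j\ge k).$$
If $\min(i,j)<k$, the product is at most $k$. ∎

Choose $\kappa\in(0,1]$ with $\nu\{\sigma>\kappa\}>0$, and condition $\nu$ on this invariant set. This only changes the constant $C_1$ in (7.2), (7.4) and (7.5). So we may assume that $\sigma>\kappa$ almost surely. Put
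$$\eta=\kappa/32,\qquad\varepsilon=\eta/(8C_0C_1).$$

Choose $D$, and then an integer $L\ge1$, such that the three conditions
$$\Delta(\xi)\le D/4,\qquad\Delta(T^L\xi)\le D/4,\qquad\ell(\xi_L)\ge R(D+2K)$$
hold together with probability at least $1-\eta/100$. Call a time $j$ **regular** for $\xi$ if $T^j\xi$ satisfies them. If $j\ge0$ is regular, the factorizations
$$\xi_m=\xi_j\cdot(\xi_j^{-1}\xi_m)\quad(m\ge j),\qquad \xi_m=\xi_j\cdot(\xi_j^{-1}\xi_{j+L})\cdot(\xi_{j+L}^{-1}\xi_m)\quad(m\ge j+L)\tag{7.6}$$
are $D$-straight.

Let $E$ be the union of the sets $E_{D+2K}(a,a')$ over all $a,a'\in B_L$ with $\ell(a),\ell(a')\ge R(D+2K)$. This is a finite set.

### Step 3. Good left and right halves

Let $k_0$ be a large integer. Call $(\xi,m)$ **left-good** if, for every $k$ with $k_0\le k\le m$:

* (L1) $\ell(\xi_{m-k}^{-1}\xi_m)\ge\kappa k$;
* (L2) at most $\eta k$ times $j\in[m-k,m)$ are irregular;
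* (L3) at most $\eta k$ times $j\in[m-k,m)$ have $\varphi(\xi_j)<\varepsilon$.

For $g,u\in G$, call $\zeta\in\Omega$ **right-good for $(g,u)$** if, for every $k\ge k_0$:

* (R1) $\ell(\zeta_k)\ge\kappa k$;
* (R2) at most $\eta k$ times $i\in[0,k)$ are irregular;
* (R3) at most $\eta k$ times $i\in[0,k)$ have $\varphi(gaub\zeta_i\gamma)\ge\varepsilon$ for some $a,b\in F$ and $\gamma\in E$.

**Lemma 7.4.** *There are $k_0$, $r'$ and a map $u:G\to B_{r'}$ such that:*

1. *$\sum_{n<m\le2n}\nu\{\xi:(\xi,m)\text{ is left-good}\}\ge n/2$ for all $n\ge k_0$;*
2. *$\nu\{\zeta:\zeta\text{ is right-good for }(g,u(g))\}\ge1/2$ for all $g\in G$.*

*Proof.* By Birkhoff's theorem, the frequency of irregular times converges almost surely in each time direction. The limit has mean at most $\eta/100$, so it is less than $\eta$ with probability at least $99/100$. Also $\sigma>\kappa$. So for all large $k_0$, conditions (R1) and (R2) hold together with probability at least $3/4$. By stationarity, the same is true of (L1) and (L2), for each $m$.

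*Condition (L3).* Let $J(\xi)=\{0\le j<2n:\varphi(\xi_j)<\varepsilon\}$. Take the largest $m\in(n,2n]$ that violates (L3), together with a violating window $[m-k,m)$. Discard the $k$ values in $(m-k,m]$ and repeat. The windows obtained are disjoint, and $J(\xi)$ has density greater than $\eta$ in each. So at most $|J(\xi)|/\eta$ values of $m$ violate (L3). By (7.5), the expectation of this bound is at most $2nC_0C_1\varepsilon/\eta=n/4$. This proves (1).

*Condition (R3).* The averages
$$A_k(\zeta)=\frac1k\sum_{i=0}^{k-1}\pi(\zeta_i)\pi(\mathbf 1_E)f$$
converge in norm almost surely, to a limit $A_\infty(\zeta)$ of norm at most $|E|$. This is the random ergodic theorem of Beck and Schwartz [BS], whose proof in our case is short. The operator $(V\Psi)(\zeta)=\pi(\zeta_1)\Psi(T\zeta)$ is unitary on $L^2(\nu;\mathcal H)$. Its ergodic averages converge almost surely on invariant vectors, and on vectors $\Psi-V\Psi$ with $\Psi$ bounded. These span a dense subspace. The maximal ergodic inequality for the scalar function $\|\Psi(\cdot)\|$ extends the convergence to all $\Psi$.

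For $1\le k\le\infty$, put
$$\Phi_k^{g,u}(\zeta)=\langle\pi(g)\pi(\mathbf 1_F)\pi(u)\pi(\mathbf 1_F)A_k(\zeta),f\rangle.$$
For finite $k$ this equals $\frac1k\sum_{i<k}\sum_{a,b\in F,\,\gamma\in E}\varphi(gaub\zeta_i\gamma)$. So all the $\Phi^{g,u}_k$ are nonnegative, and $\Phi_k^{g,u}\le\eta\varepsilon$ implies (R3) at $k$.

Choose $r'$ with $\rho^{r'}|F|^2|E|\le\eta\varepsilon/16$. Since $\|\pi(\mu^{r'})\|\le\rho^{r'}$,
$$\sum_u\mu^{r'}(u)\,\Phi_\infty^{g,u}(\zeta)\le\eta\varepsilon/16.$$
So for each $g$ there is $u(g)\in B_{r'}$ with $\int\Phi_\infty^{g,u(g)}d\nu\le\eta\varepsilon/16$. By Markov's inequality, $\Phi_\infty^{g,u(g)}\le\eta\varepsilon/2$ with probability at least $7/8$.

Enlarge $k_0$ so that, with probability at least $7/8$,
$$|F|^2\|A_k-A_\infty\|\le\eta\varepsilon/2\quad\text{for all }k\ge k_0.$$
This choice does not depend on $g$. Then (R3) holds for all $k\ge k_0$ with probability at least $3/4$, which proves (2). ∎

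### Step 4. Locating the junction

All constants are now fixed. Let $n\ge\max\{k_0,2K/\kappa\}$. Let $\mathcal P_n$ be the set of pairs
$$(g,h)=(\xi_m,\zeta_{3n-m}),$$
where $n<m\le2n$, the pair $(\xi,m)$ is left-good, and $\zeta$ is right-good for $(g,u(g))$. By (7.4) and Lemma 7.4,
$$|\mathcal P_n|\ge\frac{ne^{3\omega n}}{4C_1^2}.\tag{7.7}$$

For $(g,h)\in\mathcal P_n$, put $u=u(g)$. Choose $b\in F$ such that $u\cdot b\cdot h$ is $K$-straight. Then choose $a\in F$ such that $g\cdot a\cdot(ubh)$ is $K$-straight. Define
$$W(g,h)=g\,a\,u\,b\,h\in B_{3n+2r+r'}.$$
This five-term factorization is $2K$-straight.

**Lemma 7.5.** *There is $C_2$, independent of $n$, such that $W(g,h)=W(g',h')$ implies $|\ell(g)-\ell(g')|\le C_2$.*

*Proof.* Let $w$ be the common value, and write $w=gvh$ with $v=aub$. Put $d=\ell(g')-\ell(gv)$. We have $\ell(v)\le2r+r'$, so by symmetry it suffices to bound $d$ from above. Suppose that $d$ is large in terms of $k_0,D,K,L$.

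Write $g'=\xi_m$ with $(\xi,m)$ left-good, and $h=\zeta_{m'}$ with $\zeta$ right-good for $(g,u)$. Both $m$ and $m'$ are at least $n$. Put
$$y_i=gv\zeta_i,\qquad k=\lceil4d/\kappa\rceil,\qquad k_1=\min(k,m),\qquad k_2=\min(k,m').$$
We first show that both paths $(\xi_j)$ and $(y_i)$ cross the range of displacements $[\ell(gv),\ell(g')]$ within $k$ steps.

*Some $j\in[m-k_1,m]$ has $\ell(\xi_j)\le\ell(gv)$.* If $k_1=m$, take $j=0$. Otherwise (L2) provides a regular $j\in[m-k,m-k/2]$. By (7.6) and (L1),
$$\ell(\xi_j)\le\ell(g')+D-\kappa k/2\le\ell(g')+D-2d\le\ell(gv).$$

*Some $i\in[0,k_2]$ has $\ell(y_i)\ge\ell(g')$.* If $k_2=m'$, take $i=m'$. Then $y_i=w$, and $\ell(w)\ge\ell(g')+\ell(h')-2K\ge\ell(g')$, because $\ell(h')\ge\kappa n$. Otherwise (R2) provides a regular $i\in[k/2,k)$. The factorization $w=(gv)\cdot\zeta_i\cdot(\zeta_i^{-1}h)$ is then $(D+2K)$-straight. By (R1),
$$\ell(y_i)\ge\ell(gv)+\ell(\zeta_i)-D-2K\ge\ell(gv)+2d-D-2K\ge\ell(g').$$

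Along both paths, $\ell$ changes by at most $1$ per step. So each of the $\lfloor d\rfloor$ disjoint intervals
$$[\ell(gv)+t,\ \ell(gv)+t+1),\qquad t=0,\dots,\lfloor d\rfloor-1,$$
contains some $\ell(\xi_j)$ with $j\in[m-k_1,m]$, and some $\ell(y_i)$ with $i\in[0,k_2]$.

Call such a $j$ *bad* if it is irregular, or $\varphi(\xi_j)<\varepsilon$, or $j>m-L$. Call such an $i$ *bad* if it is irregular, or is one of the times counted in (R3), or $i>k_2-L$. Since $k_1,k_2\ge k_0$, the total number of bad indices is at most
$$4\eta k+2L\le d/2+1+2L<\lfloor d\rfloor.$$
So there are $i$ and $j$, neither bad, with $|\ell(y_i)-\ell(\xi_j)|\le1$. By (7.6), both factorizations
$$w=y_i\cdot(\zeta_i^{-1}\zeta_{i+L})\cdot(\zeta_{i+L}^{-1}h)=\xi_j\cdot(\xi_j^{-1}\xi_{j+L})\cdot(\xi_{j+L}^{-1}w)$$
are $(D+2K)$-straight. Their middle factors lie in $B_L$ and have displacement at least $R(D+2K)$.

Lemma 5.1 now gives $\xi_j=y_i\gamma$ with $\gamma\in E$. But $\varphi(\xi_j)\ge\varepsilon$ because $j$ is not bad, while $\varphi(y_i\gamma)<\varepsilon$ because $i$ is not bad. This is a contradiction. ∎

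**End of the proof of Proposition 7.1.** Fix $w$ and consider the pairs with $W(g,h)=w$. For each $a\in F$, Lemmas 7.5 and 5.1 leave at most $N(K)(C_2+1)$ possibilities for $g$. The element $g$ determines $u$, and then $b$ determines $h$. So the fibres of $W$ have size at most $|F|^2N(K)(C_2+1)$.

By (7.7), there is $c>0$ with $|B_{3n+2r+r'}|\ge c\,ne^{3\omega n}$ for all large $n$. This contradicts Theorem C(1). So (7.1) is false. ∎

## 8. Proofs of Theorems C and D

Theorem C(1) was proved in Section 5. For acylindrically hyperbolic $G$, Propositions 6.1 and 7.1 show that
$$\sup_{y\in Y}\omega_S(G_y)=\omega_S(G)\iff G\curvearrowright Y\text{ is amenable}.$$
Conjugate subgroups have the same growth rate, so $Y=G/H$ gives C(2). Taking $Y=Y_\infty$ gives C(3).

For D(1), take an amenable action of a factor $G_i$ with no finite orbit. View it as an action of $G$ and apply Proposition 6.1. Part D(2) is C(3). Part D(3) follows from B(1), since (FM) passes to finite products, as shown in Section 4. ∎
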